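\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand\AA{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\cQ{\overline{\mathbb{Q}}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cL{\mathcal{L}}
\newcommand\cS{\mathcal{S}}
\newcommand\Sha{\mathrm{III}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic hypersurfaces that split off a form]
{The Hasse principle for cubic hypersurfaces\\ that split off a form}
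\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{n-1}$ be a cubic hypersurface over $\QQ$, defined by a sum
of two forms in disjoint sets of variables. If each form has at least two
variables, we prove the Hasse principle for $n\geq 5$, which is best possible.
If one of them has a single variable, we prove it for $n\geq 8$. For $n=7$ we
show that a non-singular $X$ has a rational point as soon as it contains a line
over every $\QQ_p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n-1}$ be the hypersurface cut out by a cubic form with
rational coefficients. We call $X$ locally soluble if $X(\QQ_p)\neq\emptyset$
for every prime $p$, and we say that $X$ satisfies the Hasse principle if local
solubility implies that $X(\QQ)\neq\emptyset$. Our subject is how small $n$ can
be taken when the form ``splits off a form'', which means that it has the shape
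\begin{equation}\label{eq:split}
C_1(x_1,\ldots,x_{n_1})+C_2(y_1,\ldots,y_{n_2}),\qquad
n_1+n_2=n,\quad 1\leq n_1\leq n_2,
\end{equation}
with $C_1$ and $C_2$ non-zero.

Browning \cite{split} proved that such an $X$ has a rational point when
$n\geq 13$, and Xue and Dai \cite{xd} reached $n\geq 11$ for sums of three
forms. Both results are now contained in the theorem of Bonolis, Browning, Glas
and Wang \cite{bbgw} that every cubic form in $n\geq 10$ variables has a
non-trivial rational zero. In fewer variables there are local obstructions, and
the question becomes that of the Hasse principle. This is expected to hold for
$n\geq 5$, at least if the singular locus is small (see \cite[\S 1]{split}), and
Hooley \cite{hooley} proved it for non-singular $X$ with $n=9$.

Below nine variables, results have required forms of a much more special shape
than \eqref{eq:split}. Baker \cite{baker} treated diagonal forms in seven
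variables, and Br\"udern and Wooley \cite{bw} treated sums of four binary forms.
The work of Colliot-Th\'el\`ene and Salberger \cite{cts} covers forms that split
off a ternary norm form. Swinnerton-Dyer \cite{sd} proved the Hasse principle
for diagonal forms in five variables, assuming the finiteness of
Tate--Shafarevich groups. Colliot-Th\'el\`ene and Skorobogatov \cite{ctsk} have
recently explained how converse theorems for elliptic curves over $\QQ$ can
replace hypotheses of this kind, and we claim nothing new for diagonal forms.

Our main result makes no assumption about the shape or the singularities of
$C_1$ and $C_2$.

\begin{theorem}\label{main}
Let $X\subset\PP^{n-1}$ be defined by a cubic form \eqref{eq:split}. Then $X$
satisfies the Hasse principle provided that
$$
n\geq\begin{cases}5,&\text{if $n_1\geq 2$,}\\ 8,&\text{if $n_1=1$.}\end{cases}
$$
\end{theorem}

The first bound is best possible, since the Hasse principle fails for the
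diagonal cubic surface of Cassels and Guy \cite{cg}. One would like to have
$n\geq 5$ when $n_1=1$ as well. We have not achieved this, but we can reach
seven variables at the cost of a stronger local hypothesis.

\begin{theorem}\label{seven}
Let $X\subset\PP^6$ be a non-singular hypersurface defined by a cubic form that
splits off a form. If $X$ contains a line defined over $\QQ_p$ for every prime
$p$, then $X(\QQ)\neq\emptyset$.
\end{theorem}

The lines on $X$ form a smooth geometrically irreducible variety \cite{ak}.
By the Lang--Weil estimate and Hensel's lemma, the hypothesis therefore concerns
only finitely many primes. It is not a necessary condition, however. Thus the
Hasse principle for $(n_1,n_2)=(1,6)$ is not completely settled here, and we
say nothing about $(1,4)$ and $(1,5)$.

On applying the theorems to $tz^3-C(x)$ we learn which numbers $t$ are
represented by a cubic form $C$. A solution with $z=0$ does no harm, since
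Fowler \cite{fowler} showed that a non-degenerate cubic form in at least three
variables which has a non-trivial rational zero represents all of $\QQ^*$.

\begin{cor}
Let $C$ be a non-degenerate rational cubic form in $m$ variables.
\begin{enumerate}
\item[(i)] If $m\geq 7$, then $C$ represents $t\in\QQ^*$ over $\QQ$ if and only
if it does so over every $\QQ_p$.
\item[(ii)] If $m=6$, and $C$ is non-singular and vanishes on a projective line
over every $\QQ_p$, then $C$ represents every $t\in\QQ^*$.
\end{enumerate}
\end{cor}

For $m\geq 8$ the local conditions in (i) always hold, so that $C$ represents
all of $\QQ^*$. This was predicted in \cite[\S 1]{split}, where it is proved for
$m\geq 12$.

We do not use the circle method. Instead we find on $X$ a locally soluble
surface $f(x_1,x_2)=g(y_1,y_2)$, with $g$ sufficiently general, and we show in
\S\ref{s:binary} that such a surface has a rational point. Browning \cite{many}
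had shown that a positive proportion of these surfaces do. As in \cite{sd} and
\cite{many} we study the curves $g(y_1,y_2)=t$, by means of a $3$-isogeny whose
Selmer groups are also the subject of \cite{bes}. We shrink these groups one
prime at a time, in the manner of Mazur and Rubin \cite{mr}. The number $t$ is a
value of $f$, supplied by the theorem of Heath-Brown and Moroz \cite{hbm}, who
used their result in a similar way for certain diagonal cubic surfaces. The
rational point then comes from the rank one converse theorem at the prime $3$.

When $n_1=1$ the surface has to be constructed. As in the classical
diagonalisation arguments, this amounts to finding a line on a polar quadric of
$C_2$. The converse theorem that we use holds over $\QQ$, so we may not pass to
a quadratic extension to find the line, and we must preserve local solubility
throughout. The necessary geometry is in \S\ref{s:geom} and the local analysis
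is in \S\ref{s:local}. The theorems are deduced in \S\ref{s:proof}.

Two of our inputs are quoted from preprints. One is the converse theorem, which
for the curves we need is proved in each of \cite{kriz}, \cite{fw} and
\cite{openai}. The other is a theorem of Alexeev and Schreieder \cite{as}, which
is needed only for singular $X$ with $n_1=1$.

\begin{notat}
A form is anisotropic over a field if it has no non-trivial zero there. It is
degenerate if the hypersurface it defines is a cone. We write $\Gr(r,m)$ for the
Grassmannian of $r$-dimensional subspaces of an $m$-dimensional space, and we
identify projective lines with $2$-dimensional subspaces. The set of elements of
$\QQ_p^*$ represented by a cubic form is a union of cosets of $\QQ_p^{*3}$, and
so is open. It is all of $\QQ_p^*$ if the form has a non-singular zero over
$\QQ_p$. We use these two facts without comment.
\end{notat}

\section{Geometry of cubic hypersurfaces}\label{s:geom}

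In this section $C$ is a cubic form in $m$ variables over a field $k$ of
characteristic $0$. We begin with some known facts.

\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item[(i)] If $m\geq 4$ and $C$ has a non-trivial zero over an extension of $k$
of degree $2$ or $4$, then it has one over $k$.
\item[(ii)] If $C$ is non-degenerate and has a non-trivial zero over $k$, then
it has a non-singular zero over $k$.
\item[(iii)] Let $C$ be anisotropic. Then it is non-degenerate. If $m\geq 3$ it
is absolutely irreducible, unless $m=3$ and the curve $C=0$ has three conjugate
singular points.
\item[(iv)] If $C$ is anisotropic and $m\geq 7$, then $C$ does not vanish on any
subspace of codimension $2$ over $\overline{k}$.
\item[(v)] Let $k$ be a number field and $m\geq 4$. If the hypersurface $C=0$
has three conjugate singular points, and has points over all completions of $k$,
then it has a $k$-point.
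\end{enumerate}
\end{lemma}

\begin{proof}
In (i), a quadratic point is dealt with by taking the line through its
conjugates. The conjugates of a quartic point lie in a $\PP^3$ defined over $k$,
and a cubic surface with a closed point of degree prime to $3$ has a rational
point \cite[Theorem 6.1]{as}. For (ii), a singular zero allows us to write
$C=x_1Q(x_2,\ldots,x_m)+C'(x_2,\ldots,x_m)$ with $Q\neq 0$, and we solve for
$x_1$. Part (iii) is proved in \cite[\S 2]{split}, and (v) is the main theorem
of \cite{cts}.

For (iv) we use semistability, as is done in \cite{bbgw}. Suppose that
$C=x_1Q_1+x_2Q_2$ over $\overline k$. Give $x_1,x_2$ weight $m-2$ and the other
variables weight $-2$. Every monomial of $C$ has positive weight, so $C$ is
unstable for $\mathrm{SL}_m$. By Kempf's theorem \cite{kempf} there are
coordinates over $k$, and weights with sum zero, for which every monomial has
positive weight. Then some $x_i^3$ does not occur, and $C$ is isotropic.
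\end{proof}

\begin{lemma}\label{lem:sing}
Let $X\subset\PP^{n-1}$ be a locally soluble cubic hypersurface, with $n\geq 4$.
Suppose that $X$ has a singular point over a quadratic extension $K'$ of a
number field $K$ of degree at most $3$. Then $X(\QQ)\neq\emptyset$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:facts}(i) we may assume that $[K:\QQ]=3$. The six embeddings
of $K'$ fall into three pairs, according to their restrictions to $K$. There are
eight ways to choose one embedding from each pair. They form two classes of
four, two choices being in the same class if they differ in an even number of
pairs. Over a field $F$ of degree at most $2$ each class is Galois stable, and
so contains an orbit of size $1$, $2$ or $4$. Hence some choice is Galois stable
over an extension $F'/F$ of one of these degrees.

The corresponding singular points either include a point of degree at most $2$
over $F'$, or they are three conjugate points. In both cases
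$X(F')\neq\emptyset$, by parts (i) and (v) of Lemma \ref{lem:facts}. Part (i)
now gives a point over $F$, and then over $\QQ$.
\end{proof}

Let $T(x,y,z)=\sum_{i,j,l}(\partial_i\partial_j\partial_lC)x_iy_jz_l$. Write
$M(u)$ for the matrix of $T(u,\cdot,\cdot)$, and put
$$
H(u):=\det M(u),\quad L_u(w):=\tfrac12T(u,u,w),\quad Q_u(w):=\tfrac12T(u,w,w).
$$
Thus $M(u)u=2\nabla C(u)$ and $Q_u(u)=3C(u)$, and for a scalar $x$ we have
\begin{equation}\label{eq:taylor}
C(xu+w)=C(u)x^3+L_u(w)x^2+Q_u(w)x+C(w).
\end{equation}
Let $u^\perp$ be the kernel of $L_u$, and let $q_u$ be the restriction of $Q_u$
to $u^\perp$. If $C(u)\neq 0$ then $Q_u\cong\langle 3C(u)\rangle\perp q_u$, and
the radical of $q_u$ is $\ker M(u)$. If $C(u)=0$ and $\nabla C(u)\neq 0$, the
radical is $\langle u\rangle\oplus\ker M(u)$. These statements also hold in
characteristic $p\geq 5$.

We shall make repeated use of an observation of Davenport \cite{dav}. Suppose
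that $M$ has rank at most $r$ on a variety $Z\subset\AA^m$, and has rank exactly
$r$ at a non-singular point $u$ of $Z$. If $y\in T_uZ$, then $M(y)$ is tangent
at $M(u)$ to the variety of matrices of rank at most $r$. Therefore
\begin{equation}\label{eq:dav}
\nabla C(h)\cdot y=\tfrac12T(y,h,h)=0\qquad(y\in T_uZ,\ h\in\ker M(u)).
\end{equation}

\begin{lemma}\label{lem:codim}
The $3$-dimensional subspaces $U$ on which a quadratic form of rank $r\geq 1$
vanishes have codimension at least $\min\{r+1,6\}$ in $\Gr(3,m)$.
\end{lemma}

\begin{proof}
Those $U$ which meet the radical in dimension $j$ form a Schubert stratum of
codimension $j(r-3+j)$. Isotropy of the image of $U$ modulo the radical imposes
$(3-j)(4-j)/2$ further conditions. For $j=0,1,2,3$ the totals are $6$, $r+1$,
$2r-1$ and $3r$, and only $j=3$ can occur when $r=1$.
\end{proof}

Define
$$
I:=\{(u,U)\in\PP^{m-1}\times\Gr(3,m):Q_u|_U=0\}.
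$$
If $(u,U)\in I$, then $q_u$ vanishes on $U\cap u^\perp$, which has dimension at
least $2$. This is our main source of lines on the quadrics $q_u=0$. When $m=7$,
every $U$ defined over $k$ occurs in $I(k)$, since we need only solve six linear
equations for $u$.

\begin{lemma}\label{lem:generic}
Let $C$ be anisotropic. Then $H$ is not identically zero. If $m=7$, the points
$(u,U)\in I(k)$ with $H(u)=0$ lie in a variety of dimension at most $11$. In
particular the corresponding $U$ are not Zariski dense in $\Gr(3,7)$.
\end{lemma}

\begin{proof}
Let $Z$ be a component of the Zariski closure of the set of $u\in k^m$ with
$\rank M(u)=r$. One of these $u$ is a non-singular point of $Z$. By
\eqref{eq:dav}, $C$ vanishes on the $k$-subspace $T_uZ\cap\ker M(u)$, which must
therefore be zero. Thus $\dim Z\leq r$, and the first assertion follows. If
$m=7$ and $1\leq r\leq 6$, Lemma \ref{lem:codim} shows that the part of $I$
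above $Z$ on which the rank is $r$ has dimension at most $(r-1)+(12-r)$.
\end{proof}

\begin{lemma}\label{lem:B}
Let $k=\QQ$ and $m\geq 7$. Suppose that the hypersurface $z^3=C(x)$ is locally
soluble but has no rational point. Then the cone
$$
B:=\{u:\rank M(u)\leq 5\}\cup\{u:C(u)=H(u)=0\}
$$
has codimension at least $2$ in $\AA^m$. In particular $C\nmid H$.
\end{lemma}

\begin{proof}
The form $C$ is anisotropic, so it is irreducible and $H\neq 0$. If $B$ contains
a hypersurface, we shall find a singular zero of $C$ of the kind excluded by
Lemma \ref{lem:sing}.

Suppose first that the rank is at most $5$ on a $\QQ$-irreducible hypersurface
$P=0$. Then $P^{m-5}\mid H$, whence $\deg P\leq 3$. A general rational line
meets this hypersurface in a point $u$ to which \eqref{eq:dav} applies, defined
over a field $K$ of degree at most $3$. On $\ker M(u)$, which has dimension at
least $2$, the quadratic map $\nabla C$ takes its values in the line spanned by
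$\nabla P(u)$. It therefore has a non-trivial zero over a quadratic extension of
$K$.

Suppose next that $C\mid H$, and choose $u$ in the same way on $C=0$. Take a
non-zero $h\in\ker M(u)$ defined over $K$. It is not proportional to $u$, and
\eqref{eq:dav} gives $\nabla C(h)=\mu\nabla C(u)$ with $\mu\in K$. Then
$\nabla C(h+\sqrt{-\mu}\,u)=0$.
\end{proof}

We turn to $m=6$. Here a general $U$ no longer occurs in $I$, and another
construction is needed. Let
$$
\Gamma:=\{(u,h)\in\PP^5\times\PP^5:M(u)h=0\},\qquad
\Gamma_0:=\{(u,h)\in\Gamma:C(u)C(h)=0\}.
$$
Both sets are symmetric in $u$ and $h$.

\begin{lemma}\label{lem:gamma}
Let $C$ be non-singular, with $m=6$. Let $Z\neq\{0\}$ be an irreducible cone in
$\AA^6$ on which $M$ has generic corank $\kappa\geq 1$. Then
$\dim Z+\kappa\leq 6$, with strict inequality if $C$ vanishes on $Z$. Hence
$\dim\Gamma\leq 4$, $\dim\Gamma_0\leq 3$ and $C\nmid H$.
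\end{lemma}

\begin{proof}
Work over $\overline k$ at a general point $u\in Z$. By \eqref{eq:dav},
$\nabla C$ maps $\ker M(u)$ to the conormal space of $Z$, and it has no
non-trivial zero. Hence $\kappa\leq 6-\dim Z$, and if equality holds the map is
surjective. If $C$ also vanished on $Z$, we could then solve
$\nabla C(h)=-\nabla C(u)$ with $h\in\ker M(u)$. This would make $u+h$ a
singular zero of $C$.
\end{proof}

\begin{lemma}\label{lem:six}
Let $C$ be non-singular, with $m=6$. For every $(e,a)\in k^6\times k^6$ in a
certain dense Zariski open set, there exists $(u,U)\in I(k)$ such that
$e,a\in U$ and $C(u)H(u)\neq 0$, and such that
$$
Y_u:=\{w\in\PP^5:L_u(w)=Q_u(w)=C(w)=0\}
$$
is a non-singular complete intersection surface.
\end{lemma}

\begin{proof}
Put $b:=M(e)^{-1}M(a)a$, so that $T(u,e,b)=T(u,a,a)$ for all $u$. In other
words, the symmetric tensor $\vartheta:=eb-a^2$ is annihilated by every $Q_u$.
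If $b$ lay in $\ell:=\langle e,a\rangle$, then $\vartheta$ would be a non-zero
element of $\Sym^2\ell$. Its two factors would form a point of $\Gamma$, and
they would be distinct because $C$ is non-singular. Since $\dim\Gamma\leq 4$,
this does not happen for general $\ell$.

Thus $U:=\langle e,a,b\rangle$ has dimension $3$. The linear map
$u\mapsto Q_u|_U$ goes between spaces of dimension $6$, and its image
annihilates $\vartheta$. It therefore has a kernel, of dimension $d\geq 1$ say.
Restrict $(e,a)$ to the open set on which $d$ is least. The triples $(e,a,u)$,
with $u$ in the kernel, then form a vector bundle. We claim that its projection
to $u$ is dominant.

The tensor $\vartheta$ defines a smooth conic in $\PP(U)$, and the flag
$(e,\ell)$ consists of a point of this conic and its tangent line. Flags in
$\PP^5$ depend on $9$ parameters, so the pairs $(U,[\vartheta])$ depend on at
least $8$. For a given $U$ there are at most $d-1$ parameters for $[\vartheta]$
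and exactly $d-1$ for $[u]$. Hence our pairs $(u,U)$ fill an irreducible subset
of $I$ of dimension at least $8$. By Lemmas \ref{lem:codim} and
\ref{lem:gamma}, the part of $I$ on which $M(u)$ has rank $r\leq 5$ has
dimension at most $(r-1)+9-(r+1)=7$. Above a point of rank $6$ the fibre of $I$
has dimension $3$. The claim follows.

It remains to show that $Y_u$ is non-singular for general $u$. At a singular
point $w$ there is a non-trivial relation
$$
\alpha M(u)u+\beta M(w)u+\gamma M(w)w=0.
$$
Taking the scalar product with $u$ gives $\alpha C(u)=0$. If $C(u)\neq 0$, it
follows that $\beta\neq 0$ and $(w,\beta u+\gamma w)\in\Gamma_0$. As
$\dim\Gamma_0\leq 3$, such points $u$ fill a subset of $\PP^5$ of dimension at
most $4$.
\end{proof}

We end the section with a remark about discriminants.

\begin{lemma}\label{lem:disc}
Let $C$ be absolutely irreducible, with $m=3$. In any coordinates, the
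discriminant of the binary form $C(y_1,y_2,\alpha y_1+\beta y_2)$ is not a
square in $\overline k[\alpha,\beta]$.
\end{lemma}

\begin{proof}
A general point of the curve $C=0$ is non-singular and is not a flex, and its
tangent does not pass through $(0:0:1)$. Move this tangent in a general pencil,
with parameter $\tau$. Two of the three points of intersection separate to order
$\tau^{1/2}$, and the third is distinct from them. So the discriminant has a
simple zero at $\tau=0$.
\end{proof}

\section{Common values of binary cubic forms}\label{s:binary}

We first record our two arithmetic inputs. By a cone in $\QQ_v^2$ we mean a
subset which is stable under multiplication by $\QQ_v^*$.

\begin{lemma}\label{lem:hbm}
Let $f$ be an irreducible binary cubic form over $\QQ$, and let $S$ be a
sufficiently large finite set of primes. Let non-empty open cones
$\Omega_v\subset\QQ_v^2$ be given for $v\in S\cup\{\infty\}$. Then there exists
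$x\in\ZZ^2$, lying in every $\Omega_v$, such that
$$
f(x)=\pm q\prod_{p\in S}p^{e_p}
$$
with $q\notin S$ prime. Moreover, the class of $q$ in $\ZZ_p^*/\ZZ_p^{*2}$ may be
prescribed for each $p\in S$.
\end{lemma}

\begin{proof}
Choose $x_v\in\Omega_v$ with $f(x_v)\neq 0$. We use the theorem of Heath-Brown
and Moroz \cite{hbm} in the form of Hypothesis $(\mathrm{HH}_1)$ of
\cite[\S 9]{hw}, for one cubic form over $\QQ$. It provides an $S$-integral $x$
for which $f(x)$ is an $S$-unit times a prime $q\notin S$, with $x$ arbitrarily
close to $x_p$ for $p\in S$, and with direction arbitrarily close to that of
$x_\infty$. The $S$-unit is determined by the sign of $f(x_\infty)$ and the
valuations of the $f(x_p)$. Replacing $x_p$ by $\lambda x_p$, with
$\lambda\in\ZZ_p^*$, therefore multiplies the square class of $q$ at $p$ by
$\lambda$. Finally we clear the denominator of $x$.
\end{proof}

\begin{lemma}\label{lem:converse}
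Let $E/\QQ$ be an elliptic curve with $j$-invariant $0$. If $E(\QQ)[3]=0$ and
$\Sel_3(E)$ has order $3$, then $\Sha(E)[3]=0$.
\end{lemma}

\begin{proof}
We have $\Sel_{3^\infty}(E)[3]=\Sel_3(E)$. The quotient of $\Sel_{3^\infty}(E)$
by its divisible part carries a non-degenerate alternating pairing
\cite{cassels}, and so has even $3$-rank. Hence $\Sel_{3^\infty}(E)$ has corank
$1$. The converse theorem asserts that $E(\QQ)$ then has rank $1$; see
\cite[Theorem 1.1]{kriz}, \cite[Theorem 1.1]{fw} or \cite[Theorem 1.1]{openai}.
Thus $E(\QQ)/3E(\QQ)$ fills $\Sel_3(E)$.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $f,g$ be irreducible binary cubic forms over $\QQ$, with discriminants
$D_f,D_g$ such that $\sqrt{D_g}\notin\QQ(\sqrt{-3},\sqrt{D_f})$. If $f$ and $g$
have a common non-zero value over every $\QQ_p$, then they have one over $\QQ$.
\end{lemma}

\begin{proof}
We may assume that $f$ and $g$ are integral. Let $\omega,\chi_f,\chi$ be the
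quadratic characters attached to $-3,D_f,D_g$. By hypothesis,
$\chi\notin\{1,\omega,\chi_f,\omega\chi_f\}$.

For $t\neq 0$, let $E_t$ be the Jacobian of the plane cubic
$G_t:g(y_1,y_2)=tz^3$. It has $j$-invariant $0$. The three points of $G_t$ with
$z=0$ are collinear flexes, and so form a torsor under a subgroup
$\Phi\subset E_t$ of order $3$, on which Galois acts through $\chi$. The class
$\theta\in H^1(\QQ,\Phi)$ of this torsor is independent of $t$. It is non-zero
because $g$ is irreducible, and it maps to the class of $G_t$ in $H^1(\QQ,E_t)$.
Let $\phi:E_t\to E_t'$ be the isogeny with kernel $\Phi$. Galois acts on the
kernel $\Phi'$ of the dual isogeny $\hat\phi$ through $\omega\chi$.

Let $\cL_p(t)\subset H^1(\QQ_p,\Phi)$ and $\cL_p'(t)\subset H^1(\QQ_p,\Phi')$ be
the images of $E_t'(\QQ_p)$ and $E_t(\QQ_p)$. They depend only on the class of
$t$ in $\QQ_p^*/\QQ_p^{*3}$, and they are exact annihilators under local
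duality. We have $\theta\in\cL_p(t)$ if and only if $G_t(\QQ_p)\neq\emptyset$.
There is no condition at the real place. For $p\neq 3$ both cohomology groups
have order $\#\Phi(\QQ_p)\,\#\Phi'(\QQ_p)$. We need the following facts for
$p\nmid 6D_g$.
\begin{enumerate}
\item[(a)] If $t$ is a $p$-adic unit, both conditions are the unramified ones.
\item[(b)] If $\omega(p)=1$ and $\chi(p)=-1$, both cohomology groups vanish.
\item[(c)] If $\omega(p)=-1$ and $v_p(t)=1$, then $\cL_p(t)=0$ when $\chi(p)=1$,
and $\cL'_p(t)=0$ when $\chi(p)=-1$.
\end{enumerate}
Here (a) follows from good reduction and (b) from the formula for the order.
In (c), inertia acts on $E_t[3]$ and $E'_t[3]$ through an automorphism of order
$3$ of the curve, with fixed subgroups $\Phi$ and $\Phi'$. If $\chi(p)=1$, then
$E_t'(\QQ_p)$ has no $3$-torsion, and so is $3$-divisible. If $\chi(p)=-1$ the
same is true of $E_t(\QQ_p)$. This proves (c).

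Let $S$ contain the primes dividing $6D_fD_g$, and be large enough for Lemma
\ref{lem:hbm}. For $p\in S$ fix a common value $t_p\in\QQ_p^*$ of $f$ and $g$.
Let $R$ be a finite set of primes $p\notin S$ such that $\omega(p)=-1$ and $f$
has a linear factor modulo $p$. For $p\in R$ the form $f$ represents $t_p:=p$
over $\QQ_p$. Let $\cS(R)\subset H^1(\QQ,\Phi)$ be the finite group of classes
which lie in $\cL_p(t_p)$ for $p\in S\cup R$ and are unramified elsewhere.
Define $\cS'(R)\subset H^1(\QQ,\Phi')$ similarly. Then
$\theta\in\cS(\emptyset)$. We shall construct $R$ so that
\begin{equation}\label{eq:minimal}
\cS(R)=\langle\theta\rangle,\qquad\cS'(R)=0.
\end{equation}

Let $K$ be generated by $\sqrt{-3}$, $\sqrt{D_g}$ and the roots of $f$. The group
$\Gal(K/\QQ)$ has a normal Sylow $3$-subgroup of order $3$, on which it acts
through $\chi_f$. Since $\chi_f\neq\chi,\omega\chi$, we have
$H^1(\Gal(K/\QQ),N)=0$ for $N=\Phi,\Phi'$. Thus any $r$ independent classes in
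$H^1(\QQ,N)$ restrict to a surjection $\Gal(\cQ/K)\to N^r$. A cubic field is
linearly disjoint from the biquadratic field $\QQ(\sqrt{-3},\sqrt{D_g})$. So
there is an element $\sigma\in\Gal(\cQ/\QQ)$ which fixes a root of $f$, acts
trivially on $N$, and has $\omega(\sigma)=-1$. On multiplying $\sigma$ by an
element of $\Gal(\cQ/K)$, we can prescribe the values of our $r$ cocycles at
$\sigma$. We apply Chebotarev's theorem to such an element.

Suppose that $\theta\in\cS(R)$ and that
$\xi\in\cS(R)\setminus\langle\theta\rangle$. Taking $N=\Phi$, we obtain a prime
$p$ that may be added to $R$, with $\chi(p)=1$, $\theta_p=0$ and $\xi_p\neq 0$.
By (c), $\cS(R\cup\{p\})$ is a proper subgroup of $\cS(R)$ containing $\theta$.
If $\eta\in\cS'(R\cup\{p\})$, the reciprocity law shows that $\eta_p$ pairs
trivially with $\xi_p$. The local groups have order $3$, so $\eta_p=0$ and
$\eta\in\cS'(R)$. Thus we have made $\cS$ smaller without enlarging $\cS'$.

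Similarly, if $0\neq\eta\in\cS'(R)$, we take $N=\Phi'$ and add a prime with
$\chi(p)=-1$ and $\eta_p\neq 0$. This makes $\cS'$ smaller without enlarging
$\cS$, and it imposes no condition on $\theta$. After finitely many steps we
reach \eqref{eq:minimal}.

Now apply Lemma \ref{lem:hbm} with the set $S\cup R$. We obtain a value $t=f(x)$
which lies in $t_p\QQ_p^{*3}$ for all $p\in S\cup R$ and has exactly one other
prime factor $q$. Since $\chi\neq 1,\omega$, we may insist that $\omega(q)=1$
and $\chi(q)=-1$. By (a) and (b) we have $\Sel_\phi(E_t)=\langle\theta\rangle$
and $\Sel_{\hat\phi}(E_t')=0$. As $\Phi(\QQ)=\Phi'(\QQ)=0$, the curve $E_t$ has
no rational $3$-torsion, and the sequence
$$
0\to\Sel_\phi(E_t)\to\Sel_3(E_t)\to\Sel_{\hat\phi}(E_t')
$$
is exact. Lemma \ref{lem:converse} shows that the image of $\theta$ in
$\Sha(E_t)$ is trivial. Hence $G_t$ has a rational point. It has $z\neq 0$, and
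so $g$ represents $t$.
\end{proof}

In our applications $g$ varies in a family. We select a member by a standard
fibration argument.

\begin{lemma}\label{lem:sieve}
Let $Z\subset\AA^N$ be a closed subset of codimension at least $2$, defined by
integral equations. For every prime $p$ let $\Omega_p\subset\QQ_p^N$ be
non-empty and open. Suppose that for all large $p$ the set $\Omega_p$ contains
every $s\in\ZZ_p^N$ whose reduction is not in $Z$. Then the points of $\QQ^N$
which lie in every $\Omega_p$ are Zariski dense.
\end{lemma}

\begin{proof}
Any rational point $s_1\notin Z$ lies in $\Omega_p$ for all but finitely many
$p$. Choose a rational point $s_2$ which lies in $\Omega_p$ for the remaining
primes, and such that the line through $s_1$ and $s_2$ misses $Z(\cQ)$. Outside
a finite set of primes the reduction of this line also misses $Z$, so that
$s_1+\lambda(s_2-s_1)\in\Omega_p$ for all $\lambda\in\ZZ$. At each prime in the
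finite set we take $\lambda$ close to $0$ or to $1$, as appropriate. To avoid a
given proper subvariety, we first remove it from $\Omega_2$.
\end{proof}

Note that if $p\geq 5$, then a binary cubic form $f$ over $\ZZ_p$ with unit
discriminant represents every unit $c$. Indeed the smooth cubic curve $f=cz^3$
has a point over $\FF_p$, and so over $\QQ_p$. Either $z\neq 0$, or $f$ has a
non-singular zero.

\begin{lemma}\label{lem:family}
Let $f$ be an irreducible binary cubic form over $\QQ$. Let $g_s$ be a binary
cubic form whose coefficients are polynomials in $\QQ[s_1,\ldots,s_N]$ with no
common factor. Suppose that for each $p$ there exists $s\in\QQ_p^N$ such that
$f$ and $g_s$ have a common non-zero value over $\QQ_p$.
\begin{enumerate}
\item[(i)] There exists $s\in\QQ^N$ for which the surface $f=g_s$ is locally
soluble.
\item[(ii)] If the discriminant $D(s)$ of $g_s$ is not a square in $\cQ[s]$,
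then there exists $s\in\QQ^N$, with $D(s)\neq 0$, for which this surface has a
rational point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_p$ be the open set of $s\in\QQ_p^N$ for which there is a common
non-zero value. For large $p$ it contains every $s\in\ZZ_p^N$ with
$g_s\not\equiv 0\bmod p$, by the preceding remark. So (i) follows from Lemma
\ref{lem:sieve}.

For (ii), let $K$ be generated by $\sqrt{-3}$ and the roots of $f$. By Hilbert's
irreducibility theorem there exists $s_0\in\QQ^N$ such that $D(s_0)$ is not a
square in $K$. Choose a prime $p_0$ which splits completely in $K$, and for
which $D(s_0)$ is not a square in $\QQ_{p_0}$. Then $f$ represents all of
$\QQ_{p_0}^*$, so we may shrink $\Omega_{p_0}$ to a small neighbourhood of
$s_0$. The point $s$ given by Lemma \ref{lem:sieve} now has
$\sqrt{D(s)}\notin K$. If $g_s$ is reducible there is nothing to prove, and
otherwise we apply Lemma \ref{lem:surface}.
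\end{proof}

\section{Polar quadrics over local fields}\label{s:local}

This section concerns the equation $z^3=C(x)$, where $C$ has $m$ variables. Put
$$
f_u(z,x):=z^3-C(u)x^3.
$$
If $w$ is a zero of $q_u$, then \eqref{eq:taylor} gives
\begin{equation}\label{eq:section}
z^3-C(xu+w)=f_u(z,x)-C(w).
\end{equation}
We call $u\in\QQ_v^m$ ``admissible'' if $C(u)\neq 0$ and the following
conditions hold over $\QQ_v$.
\begin{enumerate}
\item[(A1)] The form $q_u$ contains an orthogonal sum of two hyperbolic planes.
\item[(A2)] Either $C(u)$ is a cube, or $q_u$ has a non-singular zero $w$ for
which $C(w)$ is non-zero and is represented by $f_u$.
\end{enumerate}
The admissible vectors form an open cone. A vector which is admissible for the
restriction of $C$ to a subspace is admissible for $C$.

\begin{lemma}\label{lem:admissible}
Let $C$ be a non-degenerate, absolutely irreducible cubic form over $\QQ_p$,
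with $m\geq 7$ and $C\nmid H$. If $z^3=C(x)$ has a non-trivial solution over
$\QQ_p$, then there is an admissible vector.
\end{lemma}

\begin{proof}
Suppose first that $C$ is isotropic. By Lemma \ref{lem:facts}(ii) its
$p$-adic zeros are Zariski dense in $C=0$, so there is a zero $u_0$ with
$H(u_0)\neq 0$. As $m\geq 7$, the form $Q_{u_0}$ is the sum of two hyperbolic
planes and a form that takes some non-zero value $c$. For $u$ near $u_0$ we have
$Q_u\cong Q_{u_0}$, and we can choose such a $u$ with $C(u)=(3c)^3p^{6N}$, where
$N$ is large. Then $C(u)$ is a cube and $3C(u)\in c\,\QQ_p^{*2}$. Witt
cancellation gives (A1).

Henceforth $C$ is anisotropic, and so it represents $1$. On restricting to a
subspace we may assume that $m=7$. We use the filtration introduced by Springer
\cite{springer}. Put $\nu(x):=v_p(C(x))$, and call $\nu(x)\bmod 3$ the class of
$x$. The restriction of $C$ to any $2$-dimensional subspace is irreducible, so
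its Newton polygon is a segment. Hence
\begin{equation}\label{eq:newton}
3v_p(Q_x(y))\geq\nu(x)+2\nu(y).
\end{equation}
It follows that the sets $\Lambda_j:=\{x:\nu(x)\geq j\}$ are lattices, with
$\Lambda_{j+3}=p\Lambda_j$. Write $\Lambda_0=A_0\oplus A_1\oplus A_2$, where
$A_j\subset\Lambda_j$ and $A_j/pA_j\cong V_j:=\Lambda_j/\Lambda_{j+1}$.
Polarising \eqref{eq:newton}, and using the integrality of $v_p$, we find that
\begin{equation}\label{eq:tri}
3v_p(T(x,y,w))\geq i+j+l\qquad(x\in\Lambda_i,\ y\in\Lambda_j,\ w\in\Lambda_l).
\end{equation}

The form $p^{-j}C$ induces an anisotropic cubic form $F_j$ on $V_j$. By
Chevalley's theorem $d_j:=\dim V_j\leq 3$. Since $d_0+d_1+d_2=7$, every $d_j$ is
positive and at least one equals $3$. If $d_j=3$, then $F_j$ is a product
$\lambda_1\lambda_2\lambda_3$ of independent conjugate linear forms over
$\FF_{p^3}$. For odd $p$ this has two consequences.
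\begin{enumerate}
\item[(N1)] The Hessian matrix of $F_j$ is invertible at every non-zero vector
of $V_j$, since its determinant is a non-zero multiple of $F_j$.
\item[(N2)] If $P\subset V_j$ has dimension $2$, then every quadratic form on
$P$ is the restriction of a directional derivative of $F_j$. Indeed no two of
the $\lambda_i$ are proportional on $P$, so their three products in pairs are
independent on $P$.
\end{enumerate}

The type of a subspace $U$ is the triple $(a_0,a_1,a_2)$, where $a_j$ is the
dimension of the image of $U\cap\Lambda_j$ in $V_j$. We have
$a_0+a_1+a_2=\dim U$. The type is locally constant on the Grassmannian, and
every type with $a_j\leq d_j$ occurs. By Lemma \ref{lem:generic} we can
therefore find $(u,U)\in I(\QQ_p)$ with $H(u)\neq 0$, and with $U$ of any
prescribed type of total dimension $3$. Let $W\subset U\cap u^\perp$ have
dimension $2$. Then (A1) holds, and every non-zero vector of $W$ is a
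non-singular zero of $q_u$. In checking (A2) we may assume that $C(u)$ is not a
cube.

\smallskip
\emph{Case 1: $p\equiv 2\bmod 3$.} Here $\QQ_p^*/\QQ_p^{*3}$ has order $3$, and
$f_u$ represents at least two of its elements. Take $U$ of type $(1,1,1)$. Then
$C|_W$ also represents two, and (A2) follows.

\smallskip
\emph{Case 2: $p\not\equiv 2\bmod 3$ and $d_0=3$.} Take $U$ of type $(3,0,0)$.
It suffices to show that $C$ represents $1$ on any $W$ of type $(2,0,0)$. The
reduction of $C|_W$ is an irreducible binary cubic form. For $p\geq 5$ we use
the remark before Lemma \ref{lem:family}. For $p=3$, no derivative of this form
in a non-zero direction vanishes identically, since $ax^3+by^3$ is reducible
over $\FF_3$. So its gradient is non-zero at some point of $\FF_3^2$. After a
change of sign its value there is $1$, and Hensel's lemma applies.

\smallskip
Before treating the other cases with $p=3$, we record that
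\begin{equation}\label{eq:three}
\text{$f_u$ represents all elements of valuation }
\begin{cases}1\bmod 3,&\text{if $u$ has class $0$,}\\
0\bmod 3,&\text{if $u$ has class $1$,}\\
2\bmod 3,&\text{if $u$ has class $2$.}\end{cases}
\end{equation}
To see this, scale $u$ so that $c=C(u)$ has valuation $0$, $1$ or $2$, with
$c\equiv 4$ or $7\bmod 9$ in the first case. The cubes in $\ZZ_3^*$ are the
units $\pm1\bmod 9$. The three cube classes are therefore obtained by putting
$y=0,1,2$ in $(1+3y)^3-c$, in $1-cy^3$ and in $(3y)^3-c$, respectively.

\smallskip
\emph{Case 3: $p=3$ and $d_0=2$.} Take $U$ of type $(2,0,1)$. If $u$ had class
$0$, a directional derivative of $F_0$ would vanish on $V_0$, which we have just
seen to be impossible. If $u$ has class $1$, we apply \eqref{eq:three} to a
vector of class $0$ in $W$. If $u$ has class $2$, then either $W$ contains a
vector of class $2$ and \eqref{eq:three} applies, or $W$ has type $(2,0,0)$ and
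$C|_W$ represents $1$.

\smallskip
\emph{Case 4: $p=3$ and $(d_0,d_1,d_2)=(1,3,3)$.} We shall find
$(u,U)\in I(\QQ_3)$, with $u$ of class $0$ and $a_1\geq 2$, at which the six
equations for $I$ have independent differentials. Near such a point $I(\QQ_3)$
is a manifold of dimension $12$, so by Lemma \ref{lem:generic} we may then
assume that $H(u)\neq 0$. Since $W$ contains a vector of class $1$, condition
(A2) will follow from \eqref{eq:three}.

Let $e$ generate $A_0$, and write $u=e+u_1+u_2$ with $u_j\in A_j$. By
\eqref{eq:tri}, for $x\in A_1$ and $y\in A_2$ we have
$$
\tfrac13Q_u(x+y)\equiv\tfrac13Q_e(x)+u_1\cdot\nabla F_1(x)+\beta(x,y)\bmod 3,
$$
where $\beta(x,y):=\frac13T(e,x,y)\bmod 3$.

Suppose that $\beta\neq 0$. Take $u_2=0$, and let $U$ be spanned by the graph of
a linear map $\varphi:A_1\to A_2$. Modulo $3$, the six equations
$\frac13Q_u|_U=0$ are affine linear in $(u_1,\varphi)$. Choose $y$ with
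$\beta(\cdot,y)\neq 0$, and let $P\subset V_1$ be the kernel of this linear
form. The forms $\beta(x,\varphi x)$ include all quadratic forms that vanish on
$P$. By (N2) the linear part of our system is therefore surjective, and Hensel's
lemma gives the required point.

Suppose that $\beta=0$. Fix a direct summand $P\subset A_1$ of rank $2$ and a
primitive $y\in A_2$. Let $U$ be spanned by $y$ and the graph of a linear map
$\varphi:P\to A_2$. The six equations are
$$
\tfrac13Q_u(x+\varphi x)=0,\qquad\tfrac19Q_u(y)=0,\qquad
\tfrac19T(u,x+\varphi x,y)=0\qquad(x\in P),
$$
and they have integral coefficients. Modulo $3$, the first three involve only
$u_1$. By (N2) we can solve them, and their Jacobian in $u_1$ is invertible.
Next, by (N1), we can choose $u_2$ so that $\xi:=\frac19T(u,\cdot,y)$ is a
non-zero linear form on $V_2$ with $\xi(y)=0$. This solves the fourth equation,
which does not involve $\varphi$, and whose gradient in $u_2$ is
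$\nabla F_2(y)\neq 0$. The last two equations are affine linear in $\varphi$,
with surjective linear part $\varphi\mapsto\xi\circ\varphi$. The full Jacobian
is block triangular of rank $6$, and Hensel's lemma applies again.

\smallskip
\emph{Case 5: $p\equiv 1\bmod 3$ and $d_0\leq 2$.} Here we construct $u$
directly. We have $d_i=3$ for some $i\in\{1,2\}$, and to simplify the notation we
replace $C$ by $p^{-i}C$. Then $d_0=3$. A suitably scaled vector $e$ at which
the original form is a cube has $\nu(e)=r\in\{1,2\}$, and we may suppose that
$e\in A_r$. We have $d_r\leq 2$, so that $d_s\geq 2$ for $s:=3-r$. It is enough
to find $u$ satisfying (A1), together with a non-singular zero
$w\in e+p\Lambda_0$ of $q_u$. For then $C(w)/C(e)\equiv 1\bmod p$ by
\eqref{eq:newton}, and the original form is a cube at $w$.

Let $u=u_0+u_1+u_2$, with $u_j\in A_j$ and $u_0$ primitive. Put
$P:=A_0\cap u^\perp$. Over $\FF_{p^3}$ the reduction of $Q_u|_P$ is similar to
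the form $x_1x_2+x_2x_3+x_3x_1$ on $x_1+x_2+x_3=0$. This is hyperbolic because
$p\equiv 1\bmod 3$. The extension has odd degree, so $P$ is a unimodular
hyperbolic plane. Thus $A:=\ZZ_pu\oplus P$ is unimodular for $Q_u$. Let $\pi$ be
the projection onto its orthogonal complement. For $x\in\Lambda_1$,
\eqref{eq:tri} shows that $\pi x=x-p\alpha(x)$ with $\alpha(x)\in A$, and
$$
Q_u(\pi x)=Q_u(x)-p^2Q_u(\alpha(x)).
$$
If $x\in A_2$, then $Q_u(\alpha(x))\bmod p$ is independent of $u_2$. Indeed,
changing $u_2$ alters $u$ and a basis of $A$ by elements of $\Lambda_2$, and
$T(\Lambda_0,\Lambda_2,\Lambda_2)\subset p^2\ZZ_p$. For $j=1,2$ it follows that
\begin{equation}\label{eq:level}
p^{-j}Q_u(\pi x)\equiv u_j\cdot\nabla F_j(x)+N_j(x)\bmod p\qquad(x\in A_j),
\end{equation}
where $N_j$ is a quadratic form depending only on $u_0,\ldots,u_{j-1}$.

We now choose $u_1$ and $u_2$ in turn. For $j=r$ we take $u_j$ to be a multiple
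of $e$ for which \eqref{eq:level} vanishes at $e$. This is possible because
$e\cdot\nabla F_r(e)=3F_r(e)\neq 0$. For $j=s$ we take $x\in V_s$ at which the
Hessian matrix of $F_s$ is invertible. Such an $x$ exists by (N1) if $d_s=3$,
and because the Hessian of a separable binary cubic is non-zero if $d_s=2$. We
can then choose $u_j$ so that the gradient of \eqref{eq:level} at $x$ is a
non-zero linear form vanishing at $x$.

By Hensel's lemma, $Q_u$ has a non-singular zero on $\pi A_s$. This yields a
hyperbolic plane orthogonal to $A$, which proves (A1). Finally
$Q_u(\pi e)\in p^2\ZZ_p$, so there is a primitive $h\in P$ with
$p^2Q_u(h)=-Q_u(\pi e)$. We take $w=\pi e+ph$.
\end{proof}

When $m=6$, Lemma \ref{lem:six} does not allow us to prescribe $u$, but only a
line on the quadric $Q_u=0$. Call a line $\ell\subset\PP^5$ over $\QQ_p$
``favourable'' if it has the following property. For every non-zero
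$u\in\QQ_p^6$ with $Q_u|_\ell=0$, there exists $w\in\QQ_p^6$ with
$L_u(w)=Q_u(w)=0$, such that $C(w)$ is non-zero and is represented by $f_u$.

We shall use the fact that a non-singular cubic form in six variables, over an
algebraically closed field, cannot be written as
\begin{equation}\label{eq:shape}
\lambda_0^3+\lambda_1R_1+\lambda_2R_2
\end{equation}
with linear forms $\lambda_i$ and quadratic forms $R_i$. Indeed a common zero of
these five forms would be a singular point.

\begin{lemma}\label{lem:fav}
Let $C$ be a non-singular cubic form over $\QQ$, with $m=6$, and let $X$ be the
hypersurface $z^3=C(x)$.
\begin{enumerate}
\item[(i)] There is a closed set $Z\subset\Gr(2,6)$ of codimension at least $2$
such that, for all large $p$, every line over $\QQ_p$ whose reduction is not in
$Z$ is favourable.
\item[(ii)] If $X$ contains a line over $\QQ_p$, then the favourable lines over
$\QQ_p$ contain a non-empty open set.
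\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_1$ be the set of lines $\ell$ for which there exists $(u,h)\in\Gamma_0$
with $h\in\ell$ and $Q_u|_\ell=0$. By Lemma \ref{lem:gamma} it has dimension at
most $3+3$. Let $Z_2$ be the set of lines contained in
$\langle u\rangle\oplus\ker M(u)$ for some non-trivial zero $u$ of $C$. By the
same lemma, the zeros of corank $\kappa\geq 1$ form a subset of $\PP^5$ of
dimension at most $4-\kappa$. They contribute at most
$(4-\kappa)+2(\kappa-1)\leq 6$ to the dimension of $Z_2$. Let $Z$ be the closure
of $Z_1\cup Z_2$. For large $p$, the form $C$ is non-singular modulo $p$, and the
sets defined like $Z_1$ and $Z_2$ over $\overline{\FF}_p$ lie in the reduction
of $Z$.

Let $\ell$ be as in (i), let $u$ be primitive with $Q_u|_\ell=0$, and denote
reduction by a bar. Suppose first that $\overline q_u$ has a non-singular zero
over $\FF_p$. This lies on a geometrically irreducible component of
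$\overline q_u=0$ defined over $\FF_p$, which is a hyperplane in
$\overline u^\perp$ or a quadric of rank at least $3$. The affine cone over this
component is normal. So if $C$ were zero or a cube in its geometric function
field, then $C$ would have the shape \eqref{eq:shape} over $\overline\FF_p$.
Hence the cover $z^3=C(w)$ of the component is geometrically irreducible. The
Lang--Weil estimate, which is uniform in $u$, provides a non-singular zero of
$\overline q_u$ at which $C$ is a non-zero cube. We lift it to obtain $w$.

Suppose next that all the zeros of $\overline q_u$ over $\FF_p$ lie in its
radical. Choose a primitive $w\in\ell$ with $L_u(w)=0$, so that $\overline w$ is
in the radical. If $\overline w\notin\ker M(\overline u)$, then
$C(\overline u)=0$ and $T(\overline u,\overline w,\cdot)$ is a non-zero multiple
of $L_{\overline u}$. Hence $\overline\ell\subset\overline u^\perp$, so that
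$\overline\ell$ lies in the radical. This contradicts
$\overline\ell\notin Z_2$. Therefore $\overline w\in\ker M(\overline u)$. Since
$\overline\ell\notin Z_1$, both $C(u)$ and $C(w)$ are units, and $f_u$
represents $C(w)$. This proves (i).

For (ii), let $V\subset\PP^5$ be the hypersurface $C=0$. At a general point
$x_0\in V$ we have $H(x_0)\neq 0$. Moreover every line $\langle x_0,u\rangle$
of $V$ through $x_0$ is free \cite[\S II.3]{kollar}. For a cubic this means that
\begin{equation}\label{eq:free}
M(u)u,\quad M(x_0)u,\quad M(x_0)x_0
\end{equation}
are linearly independent. Since $C$ does not have the shape \eqref{eq:shape}, it
does not vanish identically on the quadric $q_{x_0}=0$. So by \eqref{eq:taylor}
there is a line of $X$ that meets $z=0$ exactly in $x_0$. The variety of lines
on $X$ is smooth and geometrically irreducible \cite{ak}, and hence its
$\QQ_p$-points are Zariski dense. We may therefore take $x_0$ and this line to
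be defined over $\QQ_p$. Projecting to $\PP^5$, we obtain a line
$\ell_0=\langle x_0,y\rangle$ on which $C(sx_0+ty)=t^3$.

We claim that all lines close to $\ell_0$ are favourable. If not, there are
lines $\ell_i\to\ell_0$ and primitive vectors $u_i$ for which the defining
property fails. Choose primitive $w_i\in\ell_i$ with $L_{u_i}(w_i)=0$, and pass
to a subsequence with $u_i\to u$ and $w_i\to w$. If $w$ is not proportional to
$x_0$, then $C(w_i)$ is a non-zero cube for large $i$, a contradiction. Hence
$L_u(x_0)=Q_u(x_0)=0$.

If $u$ is proportional to $x_0$, then $y$ is a non-singular solution of
$L_u=Q_u=0$ with $C(y)=1$. Otherwise the vectors \eqref{eq:free} are
independent. Indeed a relation among them must involve $M(u)u$, because $M(x_0)$
is invertible. Its scalar product with $u$ gives $C(u)=0$, so that
$\langle x_0,u\rangle\subset V$, contrary to freeness. Thus $L_u$, $Q_u$ and $C$
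have independent gradients at $x_0$, and near $x_0$ there is again a
non-singular solution of $L_u=Q_u=0$ at which $C$ is a non-zero cube. In both
cases the solution persists when $u$ is replaced by $u_i$ with $i$ large. This
contradiction proves the claim.
\end{proof}

\section{Cubics that split off a form}\label{s:proof}

We now prove Theorems \ref{main} and \ref{seven}. Throughout, we assume that $X$
is locally soluble and that $X(\QQ)=\emptyset$, and we seek a contradiction. In
particular $C_1$ and $C_2$ are anisotropic over $\QQ$, and so non-degenerate. It
is convenient to write the equation of $X$ as $C_1(x)=C_2(y)$.

\subsection{The case $n_1\geq 2$}

Here $n_2\geq 3$. By parts (iii) and (v) of Lemma \ref{lem:facts}, the form
$C_2$ is absolutely irreducible. Over each $\QQ_p$ the forms $C_1$ and $C_2$
have a common non-zero value. For if a point of $X(\QQ_p)$ gives the value $0$,
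then one of them is isotropic, and it represents everything by Lemma
\ref{lem:facts}(ii).

By the Lang--Weil estimate, $C_2$ has a non-singular zero over $\QQ_p$ for all
large $p$. Weak approximation at the remaining primes gives a non-zero
$x\in\QQ^{n_1}$ such that $C_2$ represents $C_1(x)$ over every $\QQ_p$. Let $f$
be the restriction of $C_1$ to a rational $2$-dimensional subspace containing
$x$, and put
$$
g_s(y_1,y_2):=C_2(y_1w_1+y_2w_2),\qquad s=(w_1,w_2)\in\AA^{2n_2}.
$$
The coefficients $C_2(w_1)$ and $C_2(w_2)$ are coprime. By Bertini's theorem and
Lemma \ref{lem:disc}, the discriminant of $g_s$ is not a square in $\cQ[s]$.
Lemma \ref{lem:family}(ii) gives a rational point on a surface $f=g_s$, with
$w_1$ and $w_2$ independent, and hence a rational point on $X$. This settles
both theorems when $n_1\geq 2$.

\subsection{The case $n_1=1$: a reduction}

From now on $X$ is given by $z^3=C(x)$, where $C$ has $m=n-1\geq 6$ variables.

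\begin{lemma}\label{lem:reduce}
Suppose that $u\in\QQ^m$ is admissible at every place and that
$\rank q_u\geq 5$. If $m=6$, suppose also that $Y_u$ is non-singular. Then
$X(\QQ)\neq\emptyset$.
\end{lemma}

\begin{proof}
We may assume that $C$ is anisotropic and that $f_u$ is irreducible. Write
$q=q_u$, with bilinear form $b=T(u,\cdot,\cdot)$. By the Hasse--Minkowski
theorem,
$$
u^\perp=\langle e_1,e_1'\rangle\perp\langle e_2,e_2'\rangle\perp N
$$
over $\QQ$, where $q(e_i)=q(e_i')=0$ and $b(e_i,e_i')=1$. The form $b$ is not
identically zero on $N$. For $s=(a_1,a_2,\tau)\in N\times N\times\AA^1$, put
$\tau':=-\tau-b(a_1,a_2)$ and
$$
w_1:=e_1+a_1-q(a_1)e_1'+\tau e_2',\qquad
w_2:=e_2+a_2-q(a_2)e_2'+\tau'e_1'.
$$
The lines $\langle w_1,w_2\rangle$ lie on $q=0$, and form an affine chart of the
variety of such lines. Let $g_s(y_1,y_2):=C(y_1w_1+y_2w_2)$. By
\eqref{eq:section}, the surface $f_u=g_s$ is a linear section of $X$.

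We check the hypotheses of Lemma \ref{lem:family}. A common factor of $C(w_1)$
and $C(w_2)$ is a polynomial in $(a_1,\tau)$, and also a polynomial in
$(a_2,\tau')$. Setting $a_2=0$ shows that it depends only on $\tau$, and
similarly it depends only on $\tau'$. Since $\tau$ and $\tau'$ are algebraically
independent, it is constant.

If $C(u)$ is a cube in $\QQ_p$, then $f_u$ represents all of $\QQ_p^*$, and we
may take $s=0$. Otherwise let $w$ be as in (A2). After a small perturbation and
scaling, $w=e_1+ye_2+a+\alpha e_1'+\beta e_2'$ with $a\in N$. Since $q(w)=0$, we
have $w=w_1+yw_2$ for $s=(a,0,\beta)$. So the local hypothesis holds as well.

Suppose that $m\geq 7$. By Lemma \ref{lem:family}(i) the surface is locally
soluble for some rational $s$. On replacing $e_1,e_2$ by the corresponding
$w_1,w_2$, and $N$ by the new orthogonal complement, we may assume that $s=0$.
Since $\dim N\geq 2$, the form $q|_N$ has a non-trivial zero $a$ over a field
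$F$ of degree at most $2$. Then $q$ vanishes on $\Pi:=\langle e_1,e_2,a\rangle$,
and our chart contains all the lines $\langle e_1+\alpha a,e_2+\beta a\rangle$.
If $C|_\Pi$ is absolutely irreducible, Lemmas \ref{lem:disc} and
\ref{lem:family}(ii) complete the proof. If not, then over $F$ the form $C|_\Pi$
is isotropic or has three conjugate singular points. The threefold
$f_u=C|_\Pi$ contains our surface, and so has points over all completions of
$F$. In either case it has an $F$-point, by Lemma \ref{lem:facts}(v). Thus
$X(F)\neq\emptyset$, and so $X(\QQ)\neq\emptyset$.

Suppose that $m=6$. It suffices to show that the discriminant of $g_s$ is not a
square in $\cQ[s]$. The quadric threefold $q=0$ is smooth, and $Y_u$ is a K3
surface on it. Let $J$ be the variety of pairs $(w,\ell)$, where $w\in Y_u$ and
$\ell$ is a line of the quadric through $w$. Over $\cQ$ it is a $\PP^1$-bundle
over $Y_u$, so it is irreducible, and $(w,\ell)\mapsto\ell$ has degree $3$. If
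the discriminant were a square, this cover would be cyclic, generated by a
birational automorphism $\sigma$ of $J$. A K3 surface is not uniruled, so
$\sigma$ would map a general fibre of $J\to Y_u$ into a fibre. Then the lines of
the quadric through a general point of $Y_u$ would all pass through a second
point, which is absurd.
\end{proof}

\subsection{The case $n_1=1$ and $n\geq 8$}

Here $m\geq 7$. Let $B$ be as in Lemma \ref{lem:B}. Outside $B$ we have
$\nabla C(u)\neq 0$ and $\rank q_u\geq 5$, and the same holds modulo any large
prime. By Lemmas \ref{lem:B} and \ref{lem:admissible} there are admissible
vectors over every $\QQ_p$. There are also admissible vectors over $\RR$, as we
see by applying Lemma \ref{lem:generic} to the restriction of $C$ to a rational
subspace of dimension $7$.

We claim that the following holds for all large $p$. Let $u\in\ZZ_p^m$, with
$C(u)\neq 0$, and suppose that its reduction is not in $B$. Then $u$ is
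admissible provided that
\begin{equation}\label{eq:large}
p\nmid C(u)\quad\text{or}\quad p\equiv 2\bmod 3.
\end{equation}
Indeed $\overline q_u$ has rank at least $5$, which gives (A1). By Lemma
\ref{lem:facts}(iv), the reduction of $C$ vanishes on no subspace of codimension
$2$ when $p$ is large. So its restriction to $\overline u^\perp$ is not
divisible by the absolutely irreducible form $\overline q_u$. The two forms
therefore have $O_m(p^{m-3})$ common zeros over $\FF_p$, whereas
$\overline q_u$ has $\gg p^{m-2}$ non-singular zeros. Hence $q_u$ has a
non-singular zero $w$ for which $C(w)$ is a unit. Under either of the conditions
\eqref{eq:large}, $f_u$ represents every unit. This proves the claim.

Choose $u_1\in\QQ^m\setminus B$ which is admissible over $\RR$. By the claim it
is admissible at all but finitely many primes. Choose $u_2\in\QQ^m$ which is
admissible at the remaining primes, and such that the projective line through
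$u_1$ and $u_2$ misses $B$ over $\cQ$. This is possible because $B$ has
codimension at least $2$. The reduction of this line misses $B$ for all large
$p$.

We apply Lemma \ref{lem:hbm} to the irreducible form $C(x_1u_1+x_2u_2)$, with $S$
a large set of primes. For $\Omega_v$ we take the cone of $(x_1,x_2)$ such that
$u=x_1u_1+x_2u_2$ is admissible, which contains $(1,0)$ or $(0,1)$. We obtain a
rational vector $u\notin B$ which is admissible at $S\cup\{\infty\}$, and for
which $C(u)$ is an $S$-unit times a prime congruent to $2$ modulo $3$. For
$p\notin S$ the pair $(x_1,x_2)$ is non-zero modulo $p$, since $p^3\nmid C(u)$.
So $u$ is admissible at $p$ by the claim. Lemma \ref{lem:reduce} now completes
the proof of Theorem \ref{main}.

\subsection{The case $n_1=1$ and $n=7$}

Finally, suppose that $C$ is non-singular in six variables, and that $X$ contains
a line over every $\QQ_p$. Let $\Omega_p$ be the interior of the set of
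independent pairs $(e,a)\in\QQ_p^6\times\QQ_p^6$ that span a favourable line.
The pairs which are dependent, or which span a line in the set $Z$ of Lemma
\ref{lem:fav}, form a closed subset of $\AA^{12}$ of codimension at least $2$.
Lemma \ref{lem:fav} therefore shows that the hypotheses of Lemma
\ref{lem:sieve} hold. Hence there is a rational pair $(e,a)$, in the open set of
Lemma \ref{lem:six}, whose span is favourable at every prime.

Let $(u,U)$ be given by Lemma \ref{lem:six}. The form $q_u$ is non-degenerate of
rank $5$, and it vanishes on $U\cap u^\perp$. So (A1) holds at every place. Since
$Q_u$ vanishes on $\langle e,a\rangle$, condition (A2) holds at every prime, and
it is trivial over $\RR$. As $Y_u$ is non-singular, Lemma \ref{lem:reduce} gives
$X(\QQ)\neq\emptyset$. This completes the proof of Theorem \ref{seven}.

\begin{thebibliography}{99}

\bibitem{as} V. Alexeev and S. Schreieder, Two proofs of the
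Cassels--Swinnerton-Dyer conjecture for cubic surfaces. arXiv:2609.15930.

\bibitem{ak} A.B. Altman and S.L. Kleiman, Foundations of the theory of Fano
schemes. {\em Compositio Math.} {\bf 34} (1977), 3--47.

\bibitem{baker} R.C. Baker, Diagonal cubic equations, II. {\em Acta Arith.}
{\bf 53} (1989), 217--250.

\bibitem{bes} M. Bhargava, N. Elkies and A. Shnidman, The average size of the
$3$-isogeny Selmer groups of elliptic curves $y^2=x^3+k$. {\em J. London Math.
Soc.} {\bf 101} (2020), 299--327.

\bibitem{bbgw} D. Bonolis, T. Browning, J. Glas and V.Y. Wang, The
Artin--Davenport conjecture on cubic forms. arXiv:2610.08226.

\bibitem{split} T.D. Browning, Rational points on cubic hypersurfaces that split
off a form (with an appendix by J.-L. Colliot-Th\'el\`ene). {\em Compositio
Math.} {\bf 146} (2010), 853--885.

\bibitem{many} T.D. Browning, Many cubic surfaces contain rational points.
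{\em Mathematika} {\bf 63} (2017), 818--839.

\bibitem{bw} J. Br\"udern and T.D. Wooley, The addition of binary cubic forms.
{\em Philos. Trans. Roy. Soc. London Ser. A} {\bf 356} (1998), 701--737.

\bibitem{cassels} J.W.S. Cassels, Arithmetic on curves of genus $1$, IV. Proof
of the Hauptvermutung. {\em J. reine angew. Math.} {\bf 211} (1962), 95--112.

\bibitem{cg} J.W.S. Cassels and M.J.T. Guy, On the Hasse principle for cubic
surfaces. {\em Mathematika} {\bf 13} (1966), 111--120.

\bibitem{cts} J.-L. Colliot-Th\'el\`ene and P. Salberger, Arithmetic on some
singular cubic hypersurfaces. {\em Proc. London Math. Soc.} {\bf 58} (1989),
519--549.

\bibitem{ctsk} J.-L. Colliot-Th\'el\`ene and A.N. Skorobogatov, Hasse principles
from BSD for small Selmer corank. arXiv:2612.02859.

\bibitem{dav} H. Davenport, Cubic forms in sixteen variables. {\em Proc. Roy.
Soc. London Ser. A} {\bf 272} (1963), 285--303.

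\bibitem{fw} Y. Fan and X. Wan, $p$-adic Waldspurger formula for non-split
primes and converse of Gross--Zagier and Kolyvagin theorem. arXiv:2304.09806.

\bibitem{fowler} J. Fowler, A note on cubic equations. {\em Proc. Camb. Philos.
Soc.} {\bf 58} (1962), 165--169.

\bibitem{hw} Y. Harpaz and O. Wittenberg, On the fibration method for
zero-cycles and rational points. {\em Ann. of Math.} {\bf 183} (2016), 229--295.

\bibitem{hbm} D.R. Heath-Brown and B.Z. Moroz, On the representation of primes
by cubic polynomials in two variables. {\em Proc. London Math. Soc.} {\bf 88}
(2004), 289--312.

\bibitem{hooley} C. Hooley, On nonary cubic forms. {\em J. reine angew. Math.}
{\bf 386} (1988), 32--98.

\bibitem{kempf} G.R. Kempf, Instability in invariant theory. {\em Ann. of Math.}
{\bf 108} (1978), 299--316.

\bibitem{kollar} J. Koll\'ar, {\em Rational curves on algebraic varieties}.
Springer-Verlag, 1996.

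\bibitem{kriz} D. Kriz, Supersingular main conjectures, Sylvester's conjecture
and Goldfeld's conjecture. arXiv:2002.04767.

\bibitem{mr} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and
Hilbert's tenth problem. {\em Invent. Math.} {\bf 181} (2010), 541--575.

\bibitem{openai} OpenAI, The Selmer converse for elliptic curves at every prime.
Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{springer} T.A. Springer, Some properties of cubic forms over fields
with a discrete valuation. {\em Indag. Math.} {\bf 17} (1955), 512--516.

\bibitem{sd} P. Swinnerton-Dyer, The solubility of diagonal cubic surfaces.
{\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 34} (2001), 891--912.

\bibitem{xd} B. Xue and H. Dai, Rational points on cubic hypersurfaces that
split off two forms. arXiv:1211.4215.

\end{thebibliography}
\end{document}
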